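\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}

\begin{document}

\title{Higher order Fourier analysis with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

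\begin{abstract}
Szegedy proved, by an ultraproduct argument, that a bounded function with large Gowers norm on a finite abelian group correlates with an approximate higher order character. We prove such an inverse theorem with polynomial bounds and exact characters, for every order and every finite abelian group. Here a character of order $k$ is a function all of whose multiplicative derivatives are convex combinations of characters of order $k-1$. For a second notion of character we obtain correlation $\delta^{2^{O(k)}}$, which is the best possible form in both $\delta$ and $k$. We deduce that iterated dual functions have absolutely convergent character expansions, and that every bounded function has a higher order Fourier decomposition with polynomially many terms. The proofs are elementary.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a finite abelian group with the uniform probability measure, and let $\bD$ be the set of functions $f:A\to\mathbb{C}$ with $\|f\|_\infty\le 1$. We write $T^tf(x)=f(x+t)$, $\Delta_tf=\ol f\,T^tf$ and $\ip fg=\E f\ol g$. The uniformity norms of Gowers \cite{Gow1,Gow2} are given by
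\[
\|f\|_{U_1}=|\E f|,\qquad \|f\|_{U_{k+1}}^{2^{k+1}}=\E_t\|\Delta_tf\|_{U_k}^{2^k}.
\]
For $f\in\bD$, Parseval's identity gives
\begin{equation}\label{u2}
\|f\|_{U_2}^2\le\max_{\gamma}|\ip f\gamma|\le\|f\|_{U_2},
\end{equation}
where $\gamma$ runs through the linear characters of $A$.

Szegedy \cite{Sz1,Sz2} found that on an ultraproduct of finite abelian groups the norm $U_{k+1}$ is governed by characters of order $k$. These are functions of absolute value $1$ whose derivatives $\Delta_t\phi$ are all measurable with respect to the characters of order $k-1$. In \cite{Sz2} he deduced an inverse and regularity theorem for all finite abelian groups. The finite characters in that theorem are approximate, and the proof gives no bounds. This leaves the following question.

\begin{center}
{\bf Is there a polynomial inequality like (\ref{u2}) in every order?}
\end{center}

We show that there is. Moreover no error terms are needed in the definition of a character.

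\begin{definition}\label{chardef}
Let $\cC_0$ be the set of constant functions in $\bD$. Recursively let
\[
\cW_k=\conv\cC_k,\qquad
\cC_{k+1}=\{\phi:A\to\mathbb{C}~|~\Delta_t\phi\in\cW_k\text{ for every }t\in A\}.
\]
The elements of $\cC_k$ are called {\bf characters of order $k$}.
\end{definition}

Taking $t=0$ shows that $\cC_k\subseteq\bD$. The set $\cC_1$ consists of the functions $c\gamma$, where $|c|\le1$ and $\gamma$ is a linear character. Thus $\cW_1$ is the set of functions with $\sum_\gamma|\ip f\gamma|\le1$. A function of absolute value $1$ is an extreme point of $\bD$, so by induction it lies in $\cC_k$ exactly when it is a polynomial phase of degree at most $k$. Polynomial phases do not suffice for an inverse theorem on general groups (see \cite{GT}), so it is essential that the absolute value may vary. For example, let $\rho$ be smooth and compactly supported in $(0,1)$. Then the function $x\mapsto c\rho(x/q)e^{2\pi i\theta x^2}$, $0\le x<q$, is a quadratic character of $\mathbb{Z}_q$ for all $q$ and all real $\theta$, where $c>0$ depends only on $\rho$.

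\begin{theorem}[Polynomial inverse theorem]\label{main}
For every $k\ge1$ there is a constant $C_k\le 2^{O(k^6)}$ with the following property. Let $A$ be a finite abelian group, let $0<\delta\le1/2$, and let $f\in\bD$ satisfy $\|f\|_{U_{k+1}}\ge\delta$. Then there is $\phi\in\cC_k$ with
\[
|\ip f\phi|\ge\delta^{C_k}.
\]
Conversely, $|\ip f\phi|\le\|f\|_{U_{k+1}}$ for every function $f$ and every $\phi\in\cC_k$.
\end{theorem}

The other results of the paper are as follows.

\bigskip

\noindent{\bf Spectral form and the optimal exponent:}~Suppose that we only ask for the derivatives of $\phi\in\bD$ to have norm at most $1$ in the dual of $U_k$. Then we obtain correlation $\delta^{200^k}$ (Theorem \ref{spectral}). No class of functions in $\bD$ allows an exponent below $2^{k+1}/(k+2)$. We construct a self adjoint operator whose whole range consists of multiples of such characters, so multiple or close eigenvalues cause no difficulty.

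\bigskip

\noindent{\bf Absolutely convergent expansions:}~The convolution of two functions in $\bD$ lies in $\cW_1$. We prove an analogue in every order. Applying the dual function operation a bounded number of times takes $\bD$ into a bounded multiple of $\cW_k$ (Theorem \ref{absconv}).

\bigskip

\noindent{\bf Fourier regularity:}~Every $f\in\bD$ is a sum of $\epsilon^{-O_k(1)}$ characters of order $k$, up to errors of size $\epsilon$ in $U_{k+1}$ and in $L_1$ (Theorem \ref{decomp}). The terms can be grouped into nearly orthogonal components. We also give the strong form of regularity with effective bounds.

\bigskip

\noindent{\bf Rigidity and local behavior:}~If two characters $\phi,\psi$ of order $k$ are not nearly orthogonal relative to order $k-1$, then $\phi\ol\psi$ lies in a polynomially bounded multiple of $\cW_{k-1}$. Furthermore the $(k+1)$-fold derivative of a character is approximately determined by polynomially many characters of order $k-1$. The latter is the structure that appears in the inverse theorem of \cite{Sz2}.

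\bigskip

\noindent{\bf Remarks:}~We do not prove that characters are close to nilsequences of controlled complexity. In particular Theorem \ref{main} does not settle the polynomial inverse conjectures for polynomial phases or nilsequences. We also do not know whether $C_k=2^{O(k)}$ is possible in Theorem \ref{main}.

\subsection{Overview of earlier work}

Inverse theorems with explicit algebraic obstructions were proved by Green, Tao and Ziegler \cite{GTZ} for the integers and by Tao and Ziegler \cite{TZ} for $\mathbb{F}_p^n$. For general abelian groups the approach of \cite{Sz2} led to the nilspace inverse theorem \cite{Sz3,CS}. From this Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS2} recently obtained the nilsequence inverse theorem conjectured by Jamneshan and Tao \cite{JT}. These results are qualitative.

The quantitative theorems that we know of restrict either the group or the order. Quasipolynomial bounds in all orders are due to Leng, Sah and Sawhney \cite{LSS} for the integers, after work of Manners \cite{Man}, and to Mili\'cevi\'c \cite{Mil2} for $\mathbb{F}_p^n$ in high characteristic. On general groups there are quantitative theories for $U_3$ \cite{GT,JT} and for $U_4$ \cite{Mil1}. On $\mathbb{F}_p^n$, polynomial bounds were proved for $U_3$ by Gowers, Green, Manners and Tao \cite{GGMT} and for $U_4$ by Green and Peluse \cite{GP}. Where they apply, these theorems describe the correlating function more explicitly than ours.

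The closest work, besides \cite{Sz2}, is \cite{CGS1}. There a function is called a quadratic character of complexity $R$ and precision $\sigma$ if each of its derivatives is within $\sigma$, in $L_2$, of a function of dual $U_2$ norm at most $R$. Higher order characters are also introduced. That paper uses nilspace theory to prove inverse and regularity theorems with characters, without explicit bounds, and it recovers quadratic characters from eigenvectors with separated eigenvalues. In this terminology our characters have complexity $1$ and precision $0$.

Tao \cite{Tao} and Host and Kra \cite{HK} introduced higher order analogues of the Fourier algebra. Polynomial correlation with an element of these algebras is immediate, since they contain the dual function of $f$. However the dual function contains all the higher order components of $f$ at once. The problem solved here is to isolate one component at polynomial cost.

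\subsection{The method}

There are two ways of passing from an algebra of order $k-1$ to one of order $k$. One can take combinations of functions whose derivatives lie in the algebra. We call this operation $\sF$. One can also apply operators whose diagonals lie in the algebra to bounded functions. We call this operation $\sP$. Such operators come from \cite{Sz2}, and $\sP$ is a variant of the construction in \cite{Tao}.

The inverse theorem in order $k-1$ gives correlation with $\sP\cW_{k-1}$, whereas we need $\sF\cW_{k-1}$. Our main observation is that $\sP\sF$ is approximated by $\sF\sP$ at a polynomial rate with an absolute exponent. The proof starts with the Cauchy--Schwarz and path counting arguments of Gowers \cite{Gow1}, but it needs no Freiman type theorem and no symmetry argument. The second observation is that averaging over cubes turns polynomial approximation into exact membership.

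\section{Basics}

\subsection{Shift invariant algebras and their characters}

In a product, $T^t$ acts only on the function that follows it.

\begin{definition}
A {\bf ball} is a compact convex set $\cX$ with $\cW_0\subseteq\cX\subseteq\bD$ which is closed under products, conjugation and shifts. We denote by $\cB(\cX)$ the set of operators $g\mapsto\E_ta_tT^tg$ with $a_t\in\cX$ for all $t\in A$, and we put
\begin{align*}
\cC(\cX)&=\{\phi~|~\Delta_t\phi\in\cX\text{ for every }t\in A\},\\
\sF\cX&=\conv\cC(\cX),\\
\sP\cX&=\conv\{Bg~|~B\in\cB(\cX),~g\in\bD\}.
\end{align*}
\end{definition}

Thus $\cW_k=\sF^k\cW_0$ and $\cC_k=\cC(\cW_{k-1})$. We write $\phi\phi^*$ for the rank one operator
\begin{equation}\label{rankone}
\phi\phi^*g=\ip g\phi\phi=\E_y\,\ol{\Delta_y\phi}\,T^yg.
\end{equation}

\begin{lemma}\label{basic}
Let $\cX$ and $\cX'$ be balls.
\begin{enumerate}
\item We have $\cX\subseteq\cC(\cX)\subseteq\bD$, and $\cC(\cX)$ is closed under products, conjugation and shifts.
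\item If $\phi\in\cC(\cX)$ then $\phi\phi^*\in\cB(\cX)$, and $T^s\phi\,T^t\ol\phi\in\cX$ for all $s,t$.
\item If $\cX\subseteq R\cX'$ then $\cC(\cX)\subseteq\sqrt R\,\cC(\cX')$.
\item $\cB(\cX)$ is closed under composition, and $\sF\cX$ and $\sP\cX$ are balls.
\item $\sP\cW_0\subseteq\cW_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three statements follow from the definitions and (\ref{rankone}). The first implies that $\sF\cX$ is a ball. The set $\sP\cX$ is compact, lies between $\cX$ and $\bD$, and is invariant under shifts and conjugation. The fourth statement now follows from
\begin{align*}
(\E_ta_tT^t)\circ(\E_sb_sT^s)&=\E_u(\E_ta_tT^tb_{u-t})T^u,\\
(\E_ta_tT^tg)(\E_sb_sT^sh)&=\E_r\E_ta_tb_{t+r}T^t(g\,T^rh).
\end{align*}
Finally, $\sP\cW_0$ is the convex hull of the convolutions of two functions in $\bD$. These lie in $\cW_1$ by Cauchy--Schwarz and Parseval.
\end{proof}

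\subsection{Balls and Gowers norms}

We use the Gowers--Cauchy--Schwarz inequality \cite{Gow2}:
\begin{equation}\label{gcs}
\Bigl|\E_{x\in A,\,h\in A^d}\prod_{\omega\in\{0,1\}^d}g_\omega(x+\omega\cdot h)\Bigr|\le\prod_\omega\|g_\omega\|_{U_d}.
\end{equation}
We say that a ball $\cX$ has {\bf order $j$} if $|\ip fa|\le\|f\|_{U_{j+1}}$ for all $a\in\cX$ and all functions $f$. In other words the dual norm $\|a\|^*_{U_{j+1}}$ is at most $1$ on $\cX$.

\begin{lemma}\label{order}
If $\cX$ has order $j-1$ then $\sP\cX$ and $\sF\cX$ have order $j$.
\end{lemma}

\begin{proof}
For $B\in\cB(\cX)$, H\"older's inequality and (\ref{gcs}) give
\[
|\ip{Bg}f|\le\E_t\|\ol f\,T^tg\|_{U_j}
\le\bigl(\E_t\|\ol f\,T^tg\|_{U_j}^{2^j}\bigr)^{2^{-j}}
\le\|f\|_{U_{j+1}}\|g\|_{U_{j+1}}.
\]
This proves the statement for $\sP\cX$. For $\sF\cX$ take $B=\phi\phi^*$ and $g=f$.
\end{proof}

Since $\cW_0$ has order $0$, the ball $\cW_k$ has order $k$. This is the converse part of Theorem \ref{main}.

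\section{Operators with character coefficients}

\subsection{A lemma on graphs}

The next lemma is the path counting step in Gowers's proof of the Balog--Szemer\'edi theorem \cite{Gow1}. We write $\mu$ for density.

\begin{lemma}\label{paths}
Let $G\subseteq A\times A$ be a bipartite graph of density at least $\alpha>0$. Then there is a set $H$ of non-isolated left vertices with $\mu(H)\ge\alpha/2$ such that any $a,a'\in H$, not necessarily distinct, are joined by at least $2^{-12}\alpha^5|A|^3$ walks of length $4$.
\end{lemma}

\begin{proof}
Call an ordered pair of left vertices bad if it has fewer than $\alpha^2|A|/32$ common neighbors. Let $V$ be the neighborhood of a random right vertex and let $\beta|A|^2$ be the number of bad pairs in $V^2$. Then $\E\mu(V)^2\ge\alpha^2$ and $\E\beta\le\alpha^2/32$. Hence we can fix $V$ with $\mu(V)^2-16\beta\ge\alpha^2/2$.

Let $H$ be the set of $a\in V$ that form a bad pair with at most a quarter of $V$. Since $\beta\le\mu(V)^2/16$, we have $\mu(H)\ge\frac34\mu(V)\ge\alpha/2$. For $a,a'\in H$, at least $|V|/2\ge\alpha|A|/4$ vertices form a bad pair with neither of them. Each of these is the middle vertex of at least $(\alpha^2|A|/32)^2$ walks from $a$ to $a'$.
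\end{proof}

\subsection{Isolating a character}

For an operator $S=\E_t\chi_tT^t$ and a set $H\subseteq A$ we write $S_H=\E_t1_H(t)\chi_tT^t$. The operator norm on $L_2(A)$ is denoted by $\|S\|$.

\begin{proposition}\label{isolate}
Let $\cX$ be a ball and let $S=\E_t\chi_tT^t$ with $\chi_t\in\cC(\cX)$ for all $t$. Assume that $\|S\|\ge\eta$, where $0<\eta\le1/2$. Then there is a set $H\subseteq\{t~|~\chi_t\ne0\}$ with $\mu(H)\ge\eta^6$ such that
\[
\eta^{29}S_Hg\in\cC(\sP\cX)\qquad\text{for every }g\in\bD.
\]
\end{proposition}

\begin{proof}
We have $SS^*=\E_u\psi_uT^u$, where $\psi_u=\E_b\,\chi_{b+u}T^u\ol{\chi_b}\in\bD$. Put
\[
c(a,b)=\ip{\chi_a}{\psi_{a-b}T^{a-b}\chi_b}.
\]
The operator norm is at most the Hilbert--Schmidt norm, so
\[
\eta^4\le\|SS^*\|^2\le\E_u\|\psi_u\|_2^2=\E_{a,b}\,c(a,b).
\]
Let $\alpha=\eta^4/2$. Since $|c(a,b)|\le1$, the graph $G=\{(a,b)~|~|c(a,b)|\ge\alpha\}$ has density at least $\alpha$. Let $H$ be given by Lemma \ref{paths}. Then $\mu(H)\ge\eta^4/4\ge\eta^6$, and $\chi_a\ne0$ for $a\in H$.

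Each edge gives two exact identities. Let $(a,b)\in G$ and $u=a-b$. Apply (\ref{rankone}) with $\phi=\chi_a$ and $g=\psi_uT^u\chi_b$, and then with $\phi=T^u\chi_b$ and $g=\ol{\psi_u}\chi_a$. In both cases $|\ip g\phi|=|c(a,b)|\ge\alpha$. After rescaling, shifting and reindexing $y$, we obtain for every $z\in A$ that
\begin{equation}\label{edge}
\alpha T^z\chi_a=\E_y\,p_y\,T^y\psi_u\,T^{y+u}\chi_b,\qquad
\alpha T^z\chi_b=\E_y\,q_y\,T^y\ol{\psi_u}\,T^y\chi_a,
\end{equation}
with functions $p_y,q_y\in\cX$ that also depend on $a,b,z$.

For $u,y\in A^4$ let
\[
\Psi_{u,y}=T^{y_1}\psi_{u_1}\,T^{y_2}\ol{\psi_{u_2}}\,T^{y_3}\psi_{u_3}\,T^{y_4}\ol{\psi_{u_4}}\in\bD.
\]
Consider a walk $a,b,a'',b',a'$ in $G$, and put $u=(a-b,\,a''-b,\,a''-b',\,a'-b')$. Using (\ref{edge}) along its four edges, we write $\alpha^4T^s\chi_a$ as an average over $y\in A^4$ of the functions $\Psi_{u,y}T^{y_4}\chi_{a'}$, multiplied by elements of $\cX$. Since $T^{y_4}\chi_{a'}\,\ol{\chi_{a'}}\in\cX$, this gives
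\begin{equation}\label{walk}
\alpha^4\,T^s\chi_a\,\ol{\chi_{a'}}=\E_{y\in A^4}\,p'_y\Psi_{u,y},\qquad p'_y\in\cX.
\end{equation}

Now fix $r,s\in A$, and let $Q_r=\{u\in A^4~|~u_1-u_2+u_3-u_4=r\}$. This set has $|A|^3$ elements. Suppose that $t+r$ and $t$ are in $H$. The walks from $t+r$ to $t$ have distinct vectors $u$. These lie in $Q_r$ and make up a proportion at least $2^{-12}\alpha^5$ of it. We average (\ref{walk}) over these walks, give coefficient $0$ to the other elements of $Q_r$, and replace each $y_i$ by $y_i+t$. With $\kappa=2^{-12}\alpha^9$ we obtain
\begin{equation}\label{common}
\kappa\,1_H(t+r)1_H(t)\,T^s\chi_{t+r}\,\ol{\chi_t}
=\E_{u\in Q_r,\,y\in A^4}\;p^{r,s}_{t,u,y}\,T^t\Psi_{u,y},
\qquad p^{r,s}_{t,u,y}\in\cX.
\end{equation}
For the remaining $t$ this holds with zero coefficients. The point is that neither the index set $Q_r\times A^4$ nor the functions $\Psi_{u,y}$ depend on $t$.

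For $g\in\bD$ we have
\[
\Delta_s(S_Hg)=\E_{r,t}\,1_H(t+r)1_H(t)\,T^s\chi_{t+r}\,\ol{\chi_t}\;T^t(\Delta_{r+s}g).
\]
By (\ref{common}) it follows that
\[
\kappa\,\Delta_s(S_Hg)=\E_r\,\E_{u\in Q_r,\,y\in A^4}
\Bigl(\E_t\,p^{r,s}_{t,u,y}\,T^t(\Psi_{u,y}\Delta_{r+s}g)\Bigr)\in\sP\cX.
\]
This holds for every $s$, and $\kappa=2^{-21}\eta^{36}\ge\eta^{58}$.
\end{proof}

\begin{corollary}[Exchanging the two operations]\label{exchange}
Let $\cX$ be a ball, $v\in\sP\sF\cX$ and $0<\eta\le1/2$. Then there is $w\in\bD\cap\eta^{-35}\sF\sP\cX$ with $\|v-w\|_2\le\eta$.
\end{corollary}

\begin{proof}
The conclusion is preserved by convex combinations. So we can assume that $v=Sg$, where $g\in\bD$ and the coefficients of $S$ lie in $\cC(\cX)$. As long as the operator has norm at least $\eta$, we apply Proposition \ref{isolate} and replace the coefficients on the resulting set by $0$. This produces disjoint sets $H_1,\dots,H_n$ with $n\le\eta^{-6}$, whose union $H$ satisfies $\|S-S_H\|<\eta$. The function $w=S_Hg=\sum_iS_{H_i}g$ has the required properties.
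\end{proof}

\subsection{The spectral form of the inverse theorem}

The operators to which we apply Proposition \ref{isolate} come from the derivatives of $f$.

\begin{lemma}\label{derivative}
Let $\cX$ be a ball, $k\ge2$ and $c\ge2^{k+2}$. Assume that for every $0<\epsilon\le1/2$ and every $g\in\bD$ with $\|g\|_{U_k}\ge\epsilon$ there is $\chi\in\cC(\cX)$ with $|\ip g\chi|\ge\epsilon^c$. Let $0<\delta\le1/2$ and let $f\in\bD$ satisfy $\|f\|_{U_{k+1}}\ge\delta$. Then there is $S=\E_t\chi_tT^t$ with $\chi_t\in\cC(\cX)$ such that $\ip{Sf}f\ge\delta^{4c}$, and $\E(\chi_t\Delta_tf)\ge\delta^{4c}$ whenever $\chi_t\ne0$.
\end{lemma}

\begin{proof}
Since $\delta^{3\cdot2^k}\le\delta^{2^{k+1}}/2$, the set of $t$ with $\|\Delta_tf\|_{U_k}\ge\delta^3$ has density at least $\delta^{2^{k+1}}/2\ge\delta^c$. For such $t$ we can choose $\chi_t$ with $\E(\chi_t\Delta_tf)\ge\delta^{3c}$, after conjugating and adjusting the phase. For the other $t$ let $\chi_t=0$. It remains to note that $\ip{Sf}f=\E_t\E(\chi_t\Delta_tf)$.
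\end{proof}

Let $\cA_j=\sP^j\cW_0$. By Lemma \ref{order}, every $\phi\in\cC(\cA_{k-1})$ satisfies
\[
\|\phi\|_\infty\le1\qquad\text{and}\qquad\|\Delta_t\phi\|^*_{U_k}\le1\quad\text{for all }t\in A.
\]

\begin{theorem}[Spectral form of the inverse theorem]\label{spectral}
Let $k\ge1$, $0<\delta\le1/2$ and $\beta=\delta^{200^k}$. Let $f\in\bD$ satisfy $\|f\|_{U_{k+1}}\ge\delta$. Then there is a positive semidefinite operator $M$ on $L_2(A)$ of trace at most $1$ such that
\[
\ip{Mf}f\ge\beta,\qquad\text{and}\qquad Mg\in\cC(\cA_{k-1})\text{ whenever }\|g\|_1\le1.
\]
In particular $\phi=Mf$ lies in $\cC(\cA_{k-1})$ and $|\ip f\phi|\ge\beta$. Furthermore every orthonormal eigenbasis of $M$ contains a vector $v$ with $|\ip fv|^2\ge\beta/2$ and $(\beta/2)v\in\cC(\cA_{k-1})$.
\end{theorem}

\begin{proof}
For $k=1$ take $M=\gamma\gamma^*$, where $\gamma$ attains the maximum in (\ref{u2}). Let $k\ge2$. By induction Lemma \ref{derivative} applies with $\cX=\cA_{k-2}$ and $c=200^{k-1}$. Let $S$ be the resulting operator and let $\eta=\delta^{4c}$. Then $\|S\|\ge\eta$, so Proposition \ref{isolate} gives a set $H$. We have
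\[
\|S_H^*f\|_2\ge\ip{S_Hf}f\ge\eta\,\mu(H)\ge\eta^7.
\]
Put $M=\eta^{29}S_HS_H^*$. Then $\ip{Mf}f\ge\eta^{43}=\delta^{172c}\ge\beta$. The kernel of $S_H$ is bounded by $1$. Hence the trace of $M$ is at most $1$, and $S_H^*g\in\bD$ whenever $\|g\|_1\le1$. For such $g$ we get $Mg\in\cC(\sP\cA_{k-2})=\cC(\cA_{k-1})$.

For the last statement write $\ip{Mf}f=\sum_i\lambda_i|\ip f{v_i}|^2$. The terms with $\lambda_i<\beta/2$ contribute at most $\beta/2$, and $\sum_i\lambda_i\le1$. So some $i$ has both $\lambda_i\ge\beta/2$ and $|\ip f{v_i}|^2\ge\beta/2$. Finally $\lambda_iv_i=Mv_i\in\cC(\cA_{k-1})$.
\end{proof}

The exponent has to grow exponentially with $k$. Indeed $f=1_{\{0\}}$ has $\|f\|_{U_{k+1}}=|A|^{-(k+2)/2^{k+1}}$, while $|\ip f\phi|\le|A|^{-1}$ for every $\phi\in\bD$.

\section{Smoothing by cubes}

In this section $k\ge1$ is fixed, $N=2^{k+1}$, and $\omega$ runs through the non-zero elements of $\{0,1\}^{k+1}$.

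\subsection{Cubic convolutions}

The cubic convolution \cite{HK} of a system of functions $g_\omega$ is
\[
D(g_\omega)(x)=\E_{h\in A^{k+1}}\prod_{\omega}g_\omega(x+\omega\cdot h).
\]
If $g_\omega=f$ when $\omega$ has odd weight and $g_\omega=\ol f$ otherwise, we get the dual function $\cD f$. It satisfies $\ip{\cD f}f=\|f\|_{U_{k+1}}^N$. For a set $\cY$ of functions let
\[
\sD\cY=\conv\{D(g_\omega)~|~g_\omega\in\cY\text{ for all }\omega\}.
\]
By multilinearity $\sD(R\cY)=R^{N-1}\sD\cY$ and $\sD\conv\cY=\sD\cY$. For fixed $x$ each point $x+\omega\cdot h$ is uniformly distributed, so for every $\omega_0$ we have
\begin{equation}\label{l1}
\|D(g_\omega)\|_\infty\le\|g_{\omega_0}\|_1\prod_{\omega\ne\omega_0}\|g_\omega\|_\infty.
\end{equation}

\begin{lemma}\label{cubechar}
Let $\cX$ be a ball. Then $\sD\cX$ is a ball contained in $\cX$. If all $\phi_\omega$ are in $\cC(\cX)$ then $D(\phi_\omega)\in\cC(\sD\cX)$. In particular $\sD\sF\cX\subseteq\sF\sD\cX$.
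\end{lemma}

\begin{proof}
The operation $D$ commutes with shifts and conjugation, and clearly $\cW_0\subseteq\sD\cX\subseteq\cX$. A change of variables gives the usual product formula
\[
D(g_\omega)D(g'_\omega)=\E_{u\in A^{k+1}}D(g_\omega T^{\omega\cdot u}g'_\omega).
\]
So $\sD\cX$ is a ball. The same formula gives $\Delta_sD(\phi_\omega)=\E_uD(T^s\phi_\omega\,T^{\omega\cdot u}\ol{\phi_\omega})$, which lies in $\sD\cX$ by Lemma \ref{basic}.
\end{proof}

\subsection{From approximation to exact membership}

The functionals $J_\theta$ in the next proof are those of real interpolation theory \cite{BL}.

\begin{lemma}[Smoothing lemma]\label{smooth}
Let $\cZ$ be a ball, $\cY\subseteq\bD$ and $L\ge1$. Assume that for every $v\in\cY$ and $0<\eta\le1/2$ there is $w\in\eta^{-L}\cZ$ with $\|v-w\|_\infty\le\eta$. Then
\[
\sD^l\cY\subseteq8^{N^l}\cZ,\qquad\text{where }l=\lceil(k+1)\ln(4L)\rceil.
\]
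\end{lemma}

\begin{proof}
The linear span $V$ of $\cZ$ is an algebra. The norm $\|\cdot\|_\cZ$ on $V$ with unit ball $\cZ$ is shift invariant and submultiplicative, and it dominates $\|\cdot\|_\infty$. For $0<\theta\le1$ put
\[
J_\theta(g)=\|g\|_\infty^{1-\theta}\|g\|_\cZ^\theta,\qquad
\cZ_\theta=\conv\{g\in V~|~J_\theta(g)\le1\}.
\]
These sets are compact, and $\cZ_1=\cZ$. Let $\rho=k/(k+1)$. We claim that
\begin{equation}\label{gain}
\sD\cZ_{\rho\theta}\subseteq\cZ_\theta.
\end{equation}

Let $g_\omega\in V$ with $\|g_\omega\|_\infty=1$, and put $R_\omega=\|g_\omega\|_\cZ\ge1$. Fix $1\le i\le k+1$ and substitute $h_i-x$ for $h_i$ in the definition of $D$. For fixed $h$, the factors with $\omega_i=1$ become constants of absolute value at most $1$. The other factors remain shifts of the $g_\omega$. Hence
\[
\|D(g_\omega)\|_\cZ\le\prod_{\omega:\,\omega_i=0}R_\omega.
\]
Each $\omega$ has at most $k$ zero coordinates. Taking the geometric mean over $i$ therefore gives $\|D(g_\omega)\|_\cZ\le\prod_\omega R_\omega^\rho$. Since $\|D(g_\omega)\|_\infty\le1$, we obtain
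\[
J_\theta(D(g_\omega))\le\prod_\omega J_{\rho\theta}(g_\omega).
\]
Both sides are homogeneous in each $g_\omega$, so this holds without the normalization. This proves (\ref{gain}).

Now let $\theta=\rho^l\le1/(4L)$ and $v\in\cY$. Put $w_0=0$, and for $i\ge1$ let $w_i$ be an approximation of $v$ for $\eta=2^{-i}$. Then $v=\sum_{i\ge1}(w_i-w_{i-1})$ and
\[
J_\theta(w_i-w_{i-1})\le(3\cdot2^{-i})^{1-\theta}(3\cdot2^{iL})^\theta\le3\cdot2^{-i/2}.
\]
The sum of these bounds is less than $8$, so $\cY\subseteq8\cZ_\theta$. Applying (\ref{gain}) $l$ times completes the proof.
\end{proof}

\begin{proposition}\label{exact}
There is an integer $m=O(k^2)$, depending only on $k$, such that for every $j\ge0$
\[
\sD^{jm}\sP\cW_j\subseteq4^{N^{jm}}\cW_{j+1}.
\]
\end{proposition}

\begin{proof}
Let $\cX$ be a ball, $v_\omega\in\sP\sF\cX$ and $0<\eta\le1/2$. Corollary \ref{exchange} gives $w_\omega\in\bD\cap\eta^{-35(k+2)}\sF\sP\cX$ with $\|v_\omega-w_\omega\|_2\le\eta^{k+2}\le\eta/N$. Replacing the inputs one at a time and using (\ref{l1}), we get $\|D(v_\omega)-D(w_\omega)\|_\infty\le\eta$. Also $D(w_\omega)\in\eta^{-L}\sF\sP\cX$, where $L=35(k+2)N$. By convexity Lemma \ref{smooth} applies to $\cY=\sD\sP\sF\cX$ and $\cZ=\sF\sP\cX$. With $m=l+1=O(k^2)$ we obtain
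\begin{equation}\label{exactexchange}
\sD^m\sP\sF\cX\subseteq2^{N^m}\sF\sP\cX.
\end{equation}

We now use induction on $j$. The case $j=0$ is in Lemma \ref{basic}. For $j\ge1$ we apply (\ref{exactexchange}) with $\cX=\cW_{j-1}$, then Lemma \ref{cubechar}, and then the induction hypothesis together with part 3 of Lemma \ref{basic}:
\begin{align*}
\sD^{jm}\sP\cW_j&\subseteq2^{N^{jm}}\sD^{(j-1)m}\sF\sP\cW_{j-1}\\
&\subseteq2^{N^{jm}}\sF\sD^{(j-1)m}\sP\cW_{j-1}
\subseteq2^{N^{jm}}2^{N^{(j-1)m}}\sF\cW_j.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of the polynomial inverse theorem}

Smoothing a character may destroy its correlation with $f$. In the next proof a factor of lower order restores it.

\begin{lemma}\label{transfer}
For every $k\ge1$ there is $1\le E_k\le2^{O(k^5)}$ with the following property. Let $f\in\bD$, $v\in\sP\cW_{k-1}$ and $0<\eta\le1/2$, and assume that $|\ip fv|\ge\eta$. Then $|\ip f\phi|\ge\eta^{E_k}$ for some $\phi\in\cC_k$.
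\end{lemma}

\begin{proof}
We use induction on $k$. By Lemma \ref{basic} we can take $E_1=1$. Let $k\ge2$ and $\cX=\sP\cW_{k-2}$. Since $v\in\sP\sF\cW_{k-2}$, Corollary \ref{exchange} with accuracy $\eta^2$ gives $w\in\eta^{-70}\sF\cX$ with $|\ip fw|\ge\eta-\eta^2\ge\eta^2$. So there is $\phi_0\in\cC(\cX)$ with $|\ip f{\phi_0}|\ge\beta$, where $\beta=\eta^{72}$.

Let $\phi_{i+1}=\cD\phi_i$ and $n=(k-2)m$, with $m$ as in Proposition \ref{exact}. By Lemma \ref{cubechar} we have $\phi_i\in\cC(\sD^i\cX)\subseteq\cC(\cX)$. Proposition \ref{exact} and part 3 of Lemma \ref{basic} give
\begin{equation}\label{smoothchar}
2^{-N^n}\phi_n\in\cC_k.
\end{equation}
Put $\lambda_i=\ip{\phi_{i+1}}{\phi_i}=\|\phi_i\|_{U_{k+1}}^N$. The ball $\sF\cX$ has order $k$, so $\|\phi_i\|_2^2\le\|\phi_i\|_{U_{k+1}}$. Thus $\|\phi_{i+1}\|_2\ge\lambda_i\ge\|\phi_i\|_2^{2N}$. Since $\|\phi_0\|_2\ge\beta$, we get $\lambda_i\ge\beta^{(2N)^{i+1}}$. Hence $\lambda=\prod_{i<n}\lambda_i$ satisfies $\lambda\beta\ge\beta^{2(2N)^n}$.

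If $n\ge1$ then, by Lemma \ref{basic},
\[
\lambda\phi_0=(\phi_0\phi_0^*)(\phi_1\phi_1^*)\cdots(\phi_{n-1}\phi_{n-1}^*)\phi_n=\E_y\,a_yT^y\phi_n,\qquad a_y\in\cX.
\]
So there are $a\in\cX$ and $y\in A$ with $|\ip f{aT^y\phi_n}|\ge\lambda\beta$. If $n=0$ this holds with $a=1$ and $y=0$. The function $\psi=2^{-N^n}T^y\phi_n$ is in $\cC_k$ by (\ref{smoothchar}), and
\[
|\ip{f\ol\psi}a|\ge2^{-N^n}\lambda\beta\ge\beta^{3(2N)^n}.
\]
We apply the induction hypothesis to $f\ol\psi\in\bD$ and $a\in\sP\cW_{k-2}$. It gives $\chi\in\cC_{k-1}$ with $|\ip f{\psi\chi}|\ge\eta^{E_k}$, where $E_k=216(2N)^nE_{k-1}$. The product $\psi\chi$ is in $\cC_k$. Since $n=O(k^3)$, we have $E_k\le2^{O(k^4)}E_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The converse part follows from Lemma \ref{order}. By (\ref{u2}) we can take $C_1=2$. Let $k\ge2$. By induction Lemma \ref{derivative} applies with $\cX=\cW_{k-2}$ and $c=\max(C_{k-1},2^{k+2})$. It gives $v=Sf\in\sP\cW_{k-1}$ with $|\ip fv|\ge\delta^{4c}$. Lemma \ref{transfer} now proves the theorem with $C_k=4cE_k$. This recursion gives $C_k\le2^{O(k^6)}$.
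\end{proof}

\section{Decompositions and the structure of characters}

We keep the notation of the previous section. Theorem \ref{main} holds trivially for $k=0$ with $C_0=1$. We will use Maurey's sampling argument: if $w$ is a convex combination of functions bounded by $1$, then some average of $n$ of them is within $n^{-1/2}$ of $w$ in $L_2$. Indeed, an average of $n$ independent samples has mean square error at most $1/n$.

\subsection{Absolutely convergent expansions}

\begin{theorem}\label{absconv}
For every $k\ge1$ there are constants $l$ and $R$ such that $\sD^l\bD\subseteq R\cW_k$ on every finite abelian group. In particular, for every $f\in\bD$,
\[
\cD^lf=\sum_ic_i\phi_i\qquad\text{with }\phi_i\in\cC_k\text{ and }\sum_i|c_i|\le R.
\]
\end{theorem}

\begin{proof}
Write $C=C_k$. Let $v\in\sD\bD$ and $0<\epsilon\le1/2$. We claim that $v$ is within $\epsilon$ of $\epsilon^{-C}\cW_k$ in $L_1$. We use the Hahn--Banach theorem as in \cite{Gow3}. If the claim fails then there is $F$ with $\|F\|_\infty=1$ and
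\[
1\ge\operatorname{Re}\ip vF>\epsilon+\epsilon^{-C}\max_{\phi\in\cC_k}|\ip F\phi|.
\]
By (\ref{gcs}) we have $\|F\|_{U_{k+1}}>\epsilon$. Then the right hand side exceeds $1$ by Theorem \ref{main}, which is a contradiction.

Now let $v_1,\dots,v_{N-1}\in\sD\bD$ be the inputs of a cubic convolution, and let $0<\eta\le1/2$. We replace them in turn by their approximations with $\epsilon_i=\eta^{(k+2)(C+1)^{i-1}}$. By (\ref{l1}), the $i$-th replacement changes the convolution in $L_\infty$ by at most
\[
\epsilon_i\prod_{j<i}\epsilon_j^{-C}=\eta^{k+2}\le\eta/N.
\]
The final function lies in $\eta^{-L}\cW_k$, where $L=(k+2)(C+1)^N$. So Lemma \ref{smooth} applies to $\cY=\sD^2\bD$ and $\cZ=\cW_k$.
\end{proof}

\subsection{Fourier regularity}

The next theorem is a finite form of the decomposition into higher order components in \cite{Sz1,Sz2}. Decompositions with an $L_1$ error were introduced by Gowers and Wolf (see \cite{GW}), and the truncation in the proof follows Tulsiani and Wolf \cite{TW}.

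\begin{theorem}[Polynomial $k$-th order Fourier decomposition]\label{decomp}
Let $k\ge1$, $0<\epsilon\le1/2$ and $f\in\bD$.
\begin{enumerate}
\item There are $n\le\epsilon^{-4C_k}$ characters $\phi_i\in\cC_k$ such that
\[
f=\phi_1+\dots+\phi_n+g+h,\qquad\|g\|_{U_{k+1}}\le\epsilon,\quad\|g\|_2\le1,\quad\|h\|_1\le\epsilon.
\]
\item For every $0<\sigma\le1/2$ there is a partition of $\{1,\dots,n\}$ such that the sums $f_I=\sum_{i\in I}\phi_i$ over its classes satisfy
\[
f_I\in(n/\sigma)^{2nC_{k-1}}\cC_k,\qquad
\sum_{I\ne J}\|\ol{f_J}\,T^tf_I\|_{U_k}\le\sigma\quad\text{for all }t\in A.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For a function $e$ let $\Phi(e)$ be the minimum of $\|g\|_2^2+2\epsilon^{-1}\|h\|_1$ over all decompositions $e=g+h$. Minimizing pointwise shows that the best $g$ is obtained by truncating the absolute value of $e$ at $1/\epsilon$.

We start with $e=f$, for which $\Phi(e)\le1$. Suppose that the best $g$ has $\|g\|_{U_{k+1}}>\epsilon$. Theorem \ref{main}, applied to $\epsilon g$, gives $\phi\in\cC_k$ with $\ip g\phi\ge\tau$, where $\tau=\epsilon^{2C_k}$. Then
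\[
\Phi(e-\tau\phi)\le\|g-\tau\phi\|_2^2+2\epsilon^{-1}\|h\|_1\le\Phi(e)-\tau^2,
\]
and we replace $e$ by $e-\tau\phi$. The process stops after at most $\tau^{-2}$ steps. At that point $\Phi(e)\le1$ gives the bounds on $\|g\|_2$ and $\|h\|_1$.

For the second part, join $i$ and $j$ if $\|\ol{\phi_j}\,T^t\phi_i\|_{U_k}\ge\sigma/n^2$ for some $t$. Take the partition into connected components. The bound on the sum follows from the triangle inequality. Let $\nu=(\sigma/n^2)^{C_{k-1}}$. If $i$ and $j$ are joined, then Theorem \ref{main} gives $a\in\cC_{k-1}$ and $t\in A$ with $|\ip{aT^t\phi_i}{\phi_j}|\ge\nu$. By (\ref{rankone}) it follows that $\nu\phi_j=B\phi_i$ for some $B\in\cB(\cW_{k-1})$. We compose these relations along a path and multiply by $\ol{\phi_i}$. This shows that $\nu^n\,\ol{\phi_i}\,T^s\phi_j\in\cW_{k-1}$ for all $s$ and all $i,j$ in the same class. Hence $\Delta_sf_I\in n^2\nu^{-n}\cW_{k-1}$, and so $f_I\in n\nu^{-n/2}\cC_k$.
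\end{proof}

In the regularity theorem of \cite{Sz2} the structured part is bounded, and the uniform part is arbitrarily small in terms of the complexity. The standard energy increment argument (see \cite{Tao,Gow3}) gives this form too. Here the bound is effective but not polynomial.

\begin{corollary}
For every $k\ge1$, $0<\epsilon\le1/2$ and $G:\mathbb{N}\to(0,1]$ there is an effective constant $s$ with the following property. For every $f\in\bD$ there are $f'\in\bD$, $n\le s$ and $\phi_1,\dots,\phi_n\in\cC_k$ such that
\[
\|f'-\phi_1-\dots-\phi_n\|_2\le\epsilon,\qquad\|f-f'\|_{U_{k+1}}\le G(n).
\]
\end{corollary}

\begin{proof}
For a positive integer $R$ let $w_R$ be the point of the convex set $\bD\cap R\cW_k$ nearest to $f$ in $L_2$, and let $d(R)=\|f-w_R\|_2^2$. Suppose that $\|f-w_R\|_{U_{k+1}}>\sigma$, where $0<\sigma\le1$, and put $\tau=(\sigma/2)^{C_k}$. Theorem \ref{main} gives $\phi\in\cC_k$ with $\|f-w_R-\tau\phi\|_2^2\le d(R)-\tau^2$. Projecting the values of $w_R+\tau\phi$ to the unit disc does not increase the distance from $f$. On $|z|\le2$ this projection is within $\tau^2/8$ of a polynomial in $z,\ol z$ with values in the unit disc. As $\cW_k$ is a ball, we get $d(R')\le d(R)-\tau^2/2$ for some $R'\ge R$ depending only on $R,\sigma,k$. By iteration there is $R^+\ge R$, bounded in terms of $R,\sigma,k$, with $\|f-w_{R^+}\|_{U_{k+1}}\le\sigma$.

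Let $R_0=1$ and $n_i=\lceil4R_i^2/\epsilon^2\rceil$, and let $R_{i+1}=R_i^+$ with $\sigma=G(n_i)$. By convexity and the pigeonhole principle, some $i\le4/\epsilon^2$ satisfies
\[
\|w_{R_{i+1}}-w_{R_i}\|_2^2\le d(R_i)-d(R_{i+1})\le\epsilon^2/4.
\]
Take $f'=w_{R_{i+1}}$ and $n=n_i$. By sampling, $w_{R_i}$ is within $\epsilon/2$ of a sum of $n$ elements of $(R_i/n)\cC_k\subseteq\cC_k$.
\end{proof}

\subsection{Rigidity and local behavior}

On an ultraproduct, two characters of order $k$ are either orthogonal relative to order $k-1$, or they differ by a factor of order $k-1$ \cite{Sz2}. On finite groups this holds with a polynomial bound.

\begin{proposition}
Let $k\ge1$, $\phi,\psi\in\cC_k$ and $0<\delta\le1/2$. If $\|\phi\ol\psi\|_{U_k}\ge\delta$ then $\delta^{C_{k-1}}\phi\ol\psi\in\cW_{k-1}$.
\end{proposition}

\begin{proof}
The function $\xi=\phi\ol\psi$ is in $\cC_k$. Theorem \ref{main} gives $a\in\cC_{k-1}$ with $|\ip a\xi|\ge\delta^{C_{k-1}}$. By (\ref{rankone}) we have $\ip a\xi\xi=\E_y\ol{\Delta_y\xi}\,T^ya\in\cW_{k-1}$.
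\end{proof}

Let $P$ be a partition of $A$. Following \cite{Sz2}, we call $\phi$ a $(P,\epsilon)$-character of degree $k$ if the function
\[
Q(x,h)=\Delta_{h_1}\cdots\Delta_{h_{k+1}}\phi(x)
\]
is within $\epsilon$, in $L_2(A^{k+2})$, of a function that depends only on the cells containing the $N$ points $x+\omega\cdot h$. From now on $\omega=0$ is allowed. The next proposition shows that the functions in Theorem \ref{main} are characters in this sense for every $\epsilon$ at once. It is a quantitative form of Szegedy's lemma on locally pure characters.

\begin{proposition}
Let $k\ge1$, $\phi\in\cC_k$ and $0<\epsilon\le1/2$. Then $\phi$ is a $(P,\epsilon)$-character of degree $k$, where $P$ is generated by the values of at most $N\lceil4\epsilon^{-4N-2}\rceil$ characters of order $k-1$, rounded to accuracy $\epsilon^{2N+1}/(2N)$.
\end{proposition}

\begin{proof}
If $\|\phi\|_2\le\epsilon$ then $\|Q\|_2\le\epsilon$, and the trivial partition works. Otherwise Lemma \ref{order} gives $\|\phi\|_{U_{k+1}}\ge\|\phi\|_2^2\ge\epsilon^2$. So $\lambda=\E Q=\|\phi\|_{U_{k+1}}^N$ is at least $\epsilon^{2N}$. We have
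\[
\lambda Q(x,h)=\E_{x',h'}\,Q(x,h)\ol{Q(x+x',h+h')}.
\]
For fixed $x',h'$ the product on the right has the form $\prod_\omega a_\omega(x+\omega\cdot h)$, where $a_\omega$ is $\Delta_{x'+\omega\cdot h'}\phi$ or its conjugate. Hence $\lambda Q$ is a convex combination of products $\prod_\omega\chi_\omega(x+\omega\cdot h)$ with $\chi_\omega\in\cC_{k-1}$. Sampling $\lceil4\epsilon^{-4N-2}\rceil$ of these products and dividing their average by $\lambda$ approximates $Q$ within $\epsilon/2$. Rounding the values of the sampled characters inside the unit disc changes the approximation by at most $\epsilon/2$.
\end{proof}

\end{document}
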